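# Finite-time blow-up for defocusing dissipative equations of every order greater than two

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the defocusing equation $u_t+(-\Delta)^\alpha u+|u|^{p-1}u=0$ on $\mathbb R^n$ has real solutions that blow up in finite time from smooth, compactly supported data. This holds for every $\alpha>1$, every $p>1$ that is not an odd integer, and all sufficiently large $n$. The condition $\alpha>1$ is sharp. The result also covers real-analytic, uniformly convex potentials and equations of Cahn–Hilliard type. The blow-up is asymptotically self-similar, and the proof uses no computer assistance.

## 1. Introduction

The equation
$$u_t+(-\Delta)^\alpha u+|u|^{p-1}u=0,\qquad x\in\mathbb R^n, \tag{1.1}$$
is the $L^2$ gradient flow of a convex energy. Both the linear and the nonlinear term dissipate. We ask whether its solutions with smooth data stay bounded.

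### Previous results

For $0<\alpha\le1$ they do, by the maximum principle. For $\alpha>1$ the maximum principle fails, and the following is known.

- Miao, Yuan and Zhang [8] developed the local and small-data theory for all $\alpha>0$. They proved global existence for (1.1) when $p<1+4\alpha/n$, and noted that this restriction can be removed when $\alpha=1$ [8, Remark 6.3].
- For integer $\alpha$, Grunau and von Wahl [6] proved regularity of weak solutions under the growth condition $p\le 1+4\alpha/n$. Solutions of (1.1) are global throughout the energy-subcritical range $(n-2\alpha)p<n+2\alpha$; see Chaves and Galaktionov [2].
- For fourth-order equations with critical or supercritical nonlinearities of the good sign, Cholewa and Rodríguez-Bernal [3] constructed a global semigroup in $L^2$. This does not give boundedness.

Galaktionov [5, Appendix A] lists the alternative between blow-up and global regularity in the supercritical range as an open problem, and compares it with the Navier–Stokes problem. To our knowledge, no blow-up solution of (1.1) was known for any $\alpha,p,n$.

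For dispersive equations, defocusing blow-up has been established by Tao [11] for wave systems, by Merle, Raphaël, Rodnianski and Szeftel [7] for the Schrödinger equation, and recently for the real scalar wave equation [1, 9]. The mechanism found here is different.

### Results

Put $A=(-\Delta)^\alpha$. As in [8], we allow an operator of lower order to act on the nonlinearity:
$$u_t+Au+A^\theta F(u)=0,\qquad 0\le\theta<1. \tag{1.2}$$

**Theorem 1.** *Let $\alpha>1$, $0\le\theta<1$, $p>1$, and $\beta=(1-\theta)/(p-1)$. Let $f:\mathbb R\to\mathbb R$ be positively homogeneous of degree $p$ and not a polynomial. There is $n_0=n_0(\alpha,\theta,f)$ such that the following holds for every $n\ge n_0$.*

*(a) There is a real $U\in C_0(\mathbb R^n)$, $U\not\equiv0$, such that $(-t)^{-\beta}U(x/(-t)^{1/2\alpha})$ solves (1.2) with $F=f$ for $t<0$.*

*(b) Let $F\in C^1(\mathbb R)$ satisfy $F(0)=0$ and $|F'(u)-f'(u)|\le C(1+|u|)^{q-1}$ for some $q\in[1,p)$. For every sufficiently small $T>0$ there is a real $u_0\in C_c^\infty(\mathbb R^n)$ whose solution of (1.2) exists on $[0,T)$ and satisfies*
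$$(T-t)^\beta\,u\big((T-t)^{1/2\alpha}y,\,t\big)\longrightarrow U(y)\quad\text{uniformly in }y\text{ as }t\uparrow T. \tag{1.3}$$
*In particular, $\|u(t)\|_{L^\infty}\to\infty$.*

**Corollary 2.** *Let $\alpha>0$, and let $p>1$ not be an odd integer. Equation (1.1) has a global, locally in time bounded solution for every $n$ and every $u_0\in C_c^\infty(\mathbb R^n)$ if and only if $\alpha\le1$.*

The nonlinearity in (b) may be real-analytic. For example, in high dimensions there is blow-up for
$$u_t+\Delta^2u+u\sqrt{1+u^2}=0,$$
whose potential is uniformly convex. Taking $\alpha=2$ and $\theta=1/2$ gives blow-up for the Cahn–Hilliard equation $u_t=\Delta(-\Delta u+F(u))$ with a double-well nonlinearity such as $F(u)=u\sqrt{1+u^2}-2u$.

By (1.3), $\|u(t)\|_{L^r}\ge c(T-t)^{-\beta+n/(2\alpha r)}$ near $T$. Thus every subcritical Lebesgue norm in the local theory of [8] blows up.

The theorem has two limitations. We do not compute $n_0$. The method also does not apply to polynomial $f$, so odd integers $p$ in (1.1), including the cubic case, remain open.

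### Idea of the proof

The profile solves $U=-Rf(U)$ for an explicit linear operator $R$. When $\alpha>1$, the $L^\infty$ norm of $R$ grows exponentially with $n$. We can therefore look for an exponentially small profile, for which only the largest part of $R$ matters.

On functions with a suitable symmetry, that part has finite rank. It tests its input on one annulus against one high radial frequency, while its output on that annulus varies slowly. The nonlinearity must turn the slowly varying output back into high-frequency input. Since $f$ is not smooth at $0$, it does so where the zero set of $U$ is tangent to a sphere. We use the position of this tangency as an unknown and close the argument with the Poincaré–Miranda theorem.

Part (b) then follows from a stable manifold argument of finite codimension, a standard step for self-similar blow-up (compare [4]).

## 2. Setting

Write $S(t)=e^{-tA}$, and let $\|\cdot\|$ be the $L^\infty$ norm. By [8, Lemmas 2.1 and 2.2], $A^\theta S(t)$ is convolution with a radial kernel whose $L^1$ norm is $C(n)t^{-\theta}$. A solution of (1.2) is a function $u\in C([0,T);C_0)$ with
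$$u(t)=S(t)u_0-\int_0^tA^\theta S(t-t')F(u(t'))\,dt'.$$
Such solutions exist locally, are unique, and continue as long as they stay bounded.

Define
$$Rg(y)=\int_0^1\lambda^{\beta-1}\big[A^\theta S(1-\lambda)g\big](\lambda^{1/2\alpha}y)\,d\lambda. \tag{2.1}$$
This operator maps bounded measurable functions that vanish at infinity into $C_0$. Suppose that such a function satisfies
$$U=-Rf(U). \tag{2.2}$$
Then $u=(-t)^{-\beta}U(x/(-t)^{1/2\alpha})$ satisfies $u(t)=-\int_{-\infty}^tA^\theta S(t-t')f(u(t'))\,dt'$. To check this, scale to $t=-1$, substitute $t'=-1/\lambda$, and use $p\beta=1+\beta-\theta$. So Theorem 1(a) reduces to finding a nonzero solution of (2.2).

**Parameters.** Put
$$N=\frac n2,\qquad\delta=\frac\pi{2\alpha}\in\Big(0,\frac\pi2\Big),\qquad k=\cot\delta,$$
$$\Lambda=(\sin\delta)^{-N},\qquad\tau_*=\frac{kN}\alpha,\qquad\varepsilon=\frac{(\sin\delta)^\alpha}{\alpha(kN)^{\alpha-1}}.$$
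An integer $L\ge3$ will be fixed in Section 5, and then $N\to\infty$. In Sections 3–5, constants $C,c>0$ may depend on $\alpha,\theta,f,L$ and on other fixed parameters, but not on $n$. **The numbered exponents $C_0,C_1,\dots$ depend only on $\alpha,\theta,p$, and not on $L$.**

We fix an even smooth cutoff $\chi$ with $0\le\chi\le1$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. We write $\langle\tau\rangle=2+|\tau|$.

**Symmetry.** Split $y=(y',y'')\in\mathbb R^{n_1}\times\mathbb R^{n_2}$, where $n_1=\lfloor n/2\rfloor$ and $n_2=n-n_1$. Let $X$ be the Banach space of real $L^\infty$ functions that vanish at infinity and are invariant under $O(n_1)\times O(n_2)$. We use the radial variables
$$\rho=\big(|y|^2/4N\big)^\alpha,\qquad\xi=\log(\varepsilon\rho).$$

Under the uniform measure on the sphere, $|y'|^2/|y|^2$ has the Beta$(n_1/2,n_2/2)$ distribution. Let $\eta$ be this variable normalized to have mean $0$ and variance $1$, and let $w(\eta)$ be its density. Then $|\eta|\le C\sqrt N$. As $N\to\infty$, $w$ converges to the standard Gaussian density in $C^\infty_{\rm loc}$, and all its moments converge.

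Let $P_j(\eta)$ be the monic orthogonal polynomials for $w$. Their coefficients converge to those of the Hermite polynomials
$$H_0=1,\qquad H_1=\eta,\qquad H_2=\eta^2-1,\quad\dots$$
In particular $\|P_j\|\le CN^{j/2}$ for $j\le L$. On the sphere, invariant polynomials of degree at most $2j+1$ in $y$ are polynomials of degree at most $j$ in $\eta$. Hence $P_j$ is a spherical harmonic of degree $2j$.

For $g\in X$ put
$$g_j(\rho)=\frac{\int gP_jw\,d\eta}{\int P_j^2w\,d\eta},\qquad\Pi g=\sum_{j=0}^Lg_jP_j.$$
Then $\|g_j\|\le C\|g\|$. On every sphere centered at $0$, the function $(1-\Pi)g$ is orthogonal to all polynomials of degree at most $2L+1$.

## 3. Negligible parts of $R$

**Lemma 3.** *For $g\in X$:*

*(a) $\|R(1-\Pi)g\|\le C\Lambda N^{C_0-L/2}\|g\|$.*

*Moreover, for each $M$, the following hold for every sufficiently large fixed $K$:*

*(b) $\|Rg\|\le C\Lambda N^{-M}\|g\|$ if $g=0$ on $\{|y|\le N^K\}$;*

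*(c) $\|R(g-g(\lambda\,\cdot))\|\le C\Lambda N^{-M}\|g\|$ if $|\log\lambda|\le N^{-K}$.*

*Proof.* **Step 1: reduction to a complex Gaussian.** If $\theta>0$, put $\varphi(z)=z^{\alpha\theta}e^{-z^\alpha}$ and $\nu=\alpha\theta$. If $\theta=0$, put $\varphi(z)=e^{-z^\alpha}-e^{-z}$ and $\nu=1$. In the sector $|\arg\zeta|\le\delta-1/N$ we have $|\varphi(\zeta)|\le C|\zeta|^\nu e^{-c|\zeta|/N}$.

For $z>0$, write $\varphi(z)$ as a Cauchy integral over the two boundary rays. On the upper and lower ray, respectively, use
$$\frac1{z-\zeta}=e^{\pm i\vartheta}\int_0^\infty e^{-ve^{\pm i\vartheta}(z-\zeta)}\,dv,\qquad\vartheta=\frac\pi2-\delta+\frac2N.$$
There $\operatorname{Re}(e^{\pm i\vartheta}\zeta)=-|\zeta|\sin(1/N)$. Therefore
$$A^\theta S(t)=1_{\{\theta=0\}}e^{t^{1/\alpha}\Delta}+t^{-\theta}\sum_\pm\int_0^\infty m_\pm(v)\,e^{t^{1/\alpha}ve^{\pm i\vartheta}\Delta}\,dv, \tag{3.1}$$
where
$$|m_\pm(v)|\le C\int_0^\infty r^\nu e^{-cr(1+v)/N}\,dr\le CN^{1+\nu}(1+v)^{-1-\nu}.$$

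The first term in (3.1) has norm at most $1$. It is negligible in (a)–(c), because $\Lambda$ is exponentially large. Each operator under the integral is conjugate, by a dilation with factor $(2t^{1/\alpha}v/\cos\vartheta)^{1/2}$, to
$$Gg(x)=\Big(\frac\kappa{2\pi}\Big)^N\int e^{-\kappa|x-y|^2/2}g(y)\,dy,\qquad\kappa=1\mp i\tan\vartheta.$$
We have $\|G\|\le|\kappa|^N\le C\Lambda$ and $|\operatorname{Im}\kappa|\to k>0$.

**Step 2: spherical averages of $Gg$.** Let $\gamma$ be the standard Gaussian measure on $\mathbb R^n$. Let $\mu$ be the uniform probability measure on a product of one or two centered spheres, lying in orthogonal subspaces of dimension at least $N/2$. Let $r$ be the constant value of $|x|$ on its support.

The Hermite expansion reads
$$e^{\kappa x\cdot y-\kappa^2|x|^2/2}=\sum_{m\ge0}\kappa^m\mathcal H_m(x,y).$$
Here $\mathcal H_m(x,\cdot)$ is a real polynomial of degree $m$. These polynomials are orthogonal in $L^2(\gamma)$ for different $m$, and $\int\mathcal H_m(x,y)\mathcal H_m(\tilde x,y)\,d\gamma(y)=(x\cdot\tilde x)^m/m!$. We have
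$$\int Gg\,d\mu=\kappa^Ne^{(\kappa^2-\kappa)r^2/2}\sum_m\kappa^m\iint e^{(1-\kappa)|y|^2/2}g(y)\,\mathcal H_m(x,y)\,d\mu(x)\,d\gamma(y).$$
The factor $e^{(1-\kappa)|y|^2/2}$ is radial and has modulus one. Also $\operatorname{Re}(\kappa^2-\kappa)=-(\operatorname{Im}\kappa)^2$.

If $x,\tilde x$ are independent with law $\mu$, the odd moments of $x\cdot\tilde x$ vanish. A coordinate on the unit sphere of $\mathbb R^d$ has even moments bounded by those of a centered Gaussian of variance $1/d$. Hence
$$\mathbb E(x\cdot\tilde x)^{2j}\le(2j-1)!!\,(2r^4/N)^j.$$
Cauchy–Schwarz now gives
$$\Big|\int Gg\,d\mu\Big|\le C\Lambda\|g\|_{L^2(\gamma)}\,e^{-(\operatorname{Im}\kappa)^2r^2/2}\Big(\sum_{j\ge j_0}\frac{(|\kappa|^4r^4/N)^j}{j!}\Big)^{1/2}.$$
We may take $j_0=0$ for any bounded $g$. If $g\in X$ and $\Pi g=0$, the terms with $m\le 2L+1$ vanish, and we may take $j_0=L+1$. For a small fixed $c_*>0$ it follows that
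$$\Big|\int Gg\,d\mu\Big|\le C\Lambda N^{-j_0/2}e^{-cr^2}\|g\|_{L^2(\gamma)}\qquad(r^2\le c_*N). \tag{3.2}$$

For $g\in X$, the function $Gg$ is constant on orbits. So (3.2) bounds $|Gg(x)|$ when $|x|^2\le c_*N$. If $|x|^2\ge c_*N$, the orbit of $x$ contains a sphere of radius $(c_*N/2)^{1/2}$ in an affine subspace of dimension $n_1-1$ or $n_2-1$. Applying (3.2) with $j_0=0$ to a translate of $g$ gives
$$|Gg(x)|\le C\Lambda e^{-cN}\|g\|\qquad(g\in X,\ |x|^2\ge c_*N). \tag{3.3}$$

**Step 3: conclusion.** Insert (3.1) in (2.1). The weight $\lambda^{\beta-1}(1-\lambda)^{-\theta}$ is integrable, and dilations commute with $\Pi$ and with each other. By (3.3) and the bound $\|\Pi\|\le CN^{L/2}$, it suffices to estimate $G$ on $\{|x|^2\le c_*N\}$.

For (a), use (3.2) with $j_0=L+1$, together with $\|(1-\Pi)g\|_{L^2(\gamma)}\le\|g\|$.

For (b), the range $v\ge N^K$ contributes at most $C\Lambda N^{1+\nu-K\nu}\|g\|$. For $v\le N^K$, the dilated function vanishes on $\{|y|\le cN^{K/2}\}$. Its $L^2(\gamma)$ norm is at most $Ce^{-N}\|g\|$ if $K\ge2$, and (3.2) applies.

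For (c), change variables in $G[g(\lambda\,\cdot)](x)$ and differentiate the kernel with respect to $\log\lambda$. The resulting kernel has $L^1$ norm at most
$$|\kappa|^N\int\big(n+|\kappa||z||x-z|\big)\,d\gamma(z)\le CN\Lambda.$$
Integrating in $\log\lambda$ proves (c). ∎

## 4. A finite-rank approximation of $R$

**Proposition 4.** *There are $\Lambda_*>0$, $\omega\in\mathbb C$ with $|\omega|=1$, and complex functions $\Phi_j(\rho)$ and $\psi_j(\xi)$ for $0\le j\le L$, all depending on $n$, with the following properties.*

*(i) For $g\in X$,*
$$\Lambda_*^{-1}Rg=\sum_{j=0}^LP_j\operatorname{Re}\big(\Phi_jI_j(g)\big)+\mathcal Eg,\qquad I_j(g)=N^{-j}\int e^{i\tau_*\xi}\psi_j(\xi)\,g_j\,d\xi,$$
*where $\|\mathcal E\|_{X\to X}\le CN^{C_1-L/2}$.*

*(ii) We have $\psi_j\in C_c^\infty(-1,1)$, $\|\psi_j^{(m)}\|\le C(m)N^{m/2}$ for every $m\ge0$, and*
$$\psi_j(0)=\omega\,\Gamma(j+\alpha\beta)\Big(-\frac{e^{i\delta}}{\cos\delta}\Big)^j+o(1).$$

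*(iii) The function $\Phi_j$ vanishes at infinity, and $\|\Phi_j\|\le C\varepsilon^{-\beta}$. For $|\xi|\le1$,*
$$\Phi_j=e^{-\beta\xi}E_j(\xi)+O(\varepsilon^L),\qquad E_j(\xi)=1+\sum_{m=1}^Le_{jm}\varepsilon^me^{-m\xi}.$$
*The coefficients $e_{jm}$ are real and bounded, and*
$$e_{j1}\to e_j:=\frac{\Gamma(j+\alpha\beta+\alpha)}{\Gamma(j+\alpha\beta)},\qquad e_0<e_1<e_2.$$

*Proof.* We will define $\Lambda_*$ independently of $L$, with $\Lambda_*/\Lambda$ bounded above and below by fixed powers of $N$. By Lemma 3(a), assertion (i) follows if we show, for each $j\le L$, each $M$, and each radial $\phi\in X$ with $\|\phi\|\le1$, that
$$R(\phi P_j)=\Lambda_*P_j\operatorname{Re}\big(\Phi_jI_j(\phi P_j)\big)+O(\Lambda N^{-M}). \tag{4.1}$$

**Step 1: regularization.** Truncate $\phi$ to $\{|y|\le N^K\}$, then mollify it in $\xi$ at scale $N^{-K}$. For large fixed $K$, Lemma 3(b),(c) show that this changes the left side of (4.1) by $O(\Lambda N^{-M})$. The bounds in (ii), which are proved below independently of $\phi$, give the same conclusion for the right side.

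By dominated convergence we may also cut off $\phi$ near $\xi=-\infty$. Thus we may assume that $\phi\in C_c^\infty(0,\infty)$, that $\phi=0$ for $\rho\ge N^C$, and that $\|\partial_\xi^m\phi\|\le C(m)N^{Km}$.

Put $\sigma=\frac14\min(\beta,1-\theta,1/\alpha)$ and $\tilde\phi(s)=\int_0^\infty\phi(\rho)\rho^s\,d\rho/\rho$. For every $m$,
$$|\tilde\phi(2\sigma+i\tau')|\le N^{C(m)}\langle\tau'\rangle^{-m}. \tag{4.2}$$

**Step 2: an exact formula.** By the Bessel representation of the Fourier transform on spherical harmonics [10, Chapter IV],
$$\phi(\rho)=\int_0^\infty\mathcal J(\rho z)\Psi(z)\,\frac{dz}z,\qquad\mathcal J(\rho)=\text{const}\cdot|y|^{1-N}J_{N-1+2j}(|y|).$$
Here $\Psi$ is $O(z^{N/\alpha})$ at $0$ and rapidly decreasing at infinity. Applying $A$ to $\phi P_j$ multiplies $\Psi$ by $z$.

Recall that $\int_0^\infty t^{a-1}J_b(t)\,dt=2^{a-1}\Gamma(\frac{b+a}2)/\Gamma(\frac{b-a}2+1)$. We can therefore normalize $\mathcal J$ so that its Mellin transform is
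$$h_j(s)=\Gamma(j+\alpha s)\,\frac{\Gamma(N+j)}{N^{\alpha s}\,\Gamma(N+j-\alpha s)}.$$
For large $N$ this transform converges absolutely on $0<\operatorname{Re}s\le1$. Mellin inversion gives
$$\Psi(z)=\frac1{2\pi i}\int_{\operatorname{Re}s'=2\sigma}z^{s'}\frac{\tilde\phi(s')}{h_j(s')}\,ds'.$$

Write $R(\phi P_j)=(R_j\phi)P_j$. By (2.1), for $\operatorname{Re}s=\sigma$,
$$\widetilde{R_j\phi}(s)=h_j(s)\int_0^1\lambda^{\beta-s-1}\int_0^\infty z^{\theta-s}e^{-(1-\lambda)z}\Psi(z)\,\frac{dz}z\,d\lambda.$$
Insert the formula for $\Psi$ and put $a=\theta+s'-s$, so that $0<\operatorname{Re}a<1$. The $z$ integral gives $\Gamma(a)(1-\lambda)^{-a}$. The $\lambda$ integral then gives $\Gamma(\beta-s)\Gamma(1-a)/\Gamma(p\beta-s')$. Hence
$$R_j\phi(\rho)=\frac1{(2\pi i)^2}\int_{\mathcal C}\int_{\operatorname{Re}s'=2\sigma}\rho^{-s}\,\mathcal K(s,s')\,\tilde\phi(s')\,ds'\,ds, \tag{4.3}$$
where
$$\mathcal K(s,s')=\frac{h_j(s)\,\Gamma(\beta-s)}{h_j(s')\,\Gamma(p\beta-s')}\cdot\frac\pi{\sin\pi(\theta+s'-s)}.$$
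Absolute convergence of (4.3) follows from the bounds in Step 3.

For $\rho\ge1$ we take $\mathcal C$ to be the line $\operatorname{Re}s=\sigma$. For $\rho<1$ we move it to $\operatorname{Re}s=-\sigma$. This crosses a pole only when $j=0$, at $s=0$, and we include its residue in the symbol $\int_{\mathcal C}$. The residue satisfies the estimates below with $\operatorname{Im}s=0$. In all cases $|\rho^{-s}|\le1$.

**Step 3: localization in frequency.** Write $\tau=\operatorname{Im}s$ and $\tau'=\operatorname{Im}s'$, and define
$$\Theta(\tau)=\int_0^{|\tau|}\Big(\alpha\operatorname{arccot}\frac{\alpha v}N-\frac\pi2\Big)\,dv.$$
For bounded $\operatorname{Re}s$, away from poles, Stirling's formula gives uniformly in large $N$
$$|h_j(s)|=\langle\tau\rangle^{O(1)}e^{-\Theta(\tau)-\pi|\tau|/2}. \tag{4.4}$$
On $(0,\infty)$, the derivative $\Theta'$ decreases, exceeds $-\pi/2$, and vanishes at $\tau_*$. Moreover,
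$$|\Theta'(v)|\ge c\min\big(1,|v-\tau_*|/N\big),\qquad\Theta(\tau_*)=\frac N2\log(1+k^2)=\log\Lambda.$$
By (4.4), $|\mathcal K|\le\langle\tau\rangle^C\langle\tau'\rangle^Ce^\Xi$, where
$$\Xi=\Theta(\tau')-\Theta(\tau)+\pi\big(|\tau'|-|\tau|-|\tau'-\tau|\big).$$

If $|\tau|\ge|\tau'|$, then $\Xi\le-\pi|\tau-\tau'|$. By (4.2), this region contributes at most $N^C$ to (4.3).

If $|\tau|<|\tau'|$, then
$$\Xi\le\Theta(\tau')-\Theta(\tau)=\log\Lambda-\int_{\mathcal D}|\Theta'|,$$
where $\mathcal D$ is the symmetric difference of $[0,\tau_*]$ and $[|\tau|,|\tau'|]$. If $|\tau|>\sqrt N$, then $\mathcal D$ contains $[0,\sqrt N]$. Otherwise it contains the open interval between $\tau_*$ and $|\tau'|$. So $\Xi\le\log\Lambda-cN^{1/5}$ unless
$$|\tau|\le\sqrt N\quad\text{and}\quad\big||\tau'|-\tau_*\big|\le N^{3/5}.$$

Up to an error $O(\Lambda N^{-\infty})$, we may thus restrict (4.3) to $|\tau|\le\sqrt N$ and insert the factor $\chi((|\tau'|-\tau_*)/N^{3/5})$. The contributions of $\tau'>0$ and $\tau'<0$ are complex conjugates. In the former,
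$$\frac\pi{\sin\pi(\theta+s'-s)}=-2\pi i\,e^{i\pi(\theta+s'-s)}\big(1+O(e^{-cN})\big),$$
so the double integral factors. Define
$$\Phi_j(\rho)=\frac{\varepsilon^{-\beta}}{2\pi i\,h_j(\beta)}\int_{\mathcal C,\ |\tau|\le\sqrt N}\rho^{-s}h_j(s)\Gamma(\beta-s)e^{i\pi(\beta-s)}\,ds,$$
$$D_j(s)=\frac{e^{i\pi s}\varepsilon^{-s}}{h_j(s)\Gamma(p\beta-s)}.$$
Since $\tilde\phi(s')=\varepsilon^{-s'}\int e^{s'\xi}\phi\,d\xi$, we obtain, up to $O(\Lambda N^{-\infty})$,
$$R_j\phi=\operatorname{Re}\Big[-2ie^{i\pi(\theta-\beta)}\varepsilon^\beta h_j(\beta)\,\Phi_j\iint D_j(s')\,\chi\Big(\frac{\tau'-\tau_*}{N^{3/5}}\Big)e^{s'\xi}\phi\,d\tau'\,d\xi\Big]. \tag{4.5}$$

**Step 4: the functions $\Phi_j$.** For fixed $s$ we have $h_j(s)\to\Gamma(j+\alpha s)$. On $|\tau|\le\sqrt N$ we have $\Theta(\tau)\ge c|\tau|$. By (4.4), the integrand defining $\Phi_j$ is therefore bounded by $Ce^{-c|\tau|}|\rho^{-s}|$ away from its poles. Thus $|\Phi_j|\le C\varepsilon^{-\beta}\min(1,\rho^{-\sigma})$.

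For $|\xi|\le1$, move the contour to $\operatorname{Re}s=\beta+L+\frac12$. The new contour and the horizontal segments contribute $O(\varepsilon^L)$. The poles at $s=\beta+m$, for $0\le m\le L$, give the expansion in (iii), with
$$e_{jm}=\frac{h_j(\beta+m)}{m!\,h_j(\beta)}.$$
Finally, $e_{j+1}/e_j=(j+\alpha\beta+\alpha)/(j+\alpha\beta)>1$. This proves (iii).

**Step 5: the functions $\psi_j$.** Let $s_*=2\sigma+i\tau_*$. For complex $s$ with $|s-s_*|\le3N^{3/5}$, Stirling's formula gives
$$\frac{D_0'(s)}{D_0(s)}=i\pi-\log\varepsilon-\alpha\log(\alpha s)-\alpha\log\Big(1-\frac{\alpha s}N\Big)+\log(-s)+O(N^{-1}).$$
The explicit expression vanishes at $s=i\tau_*$. Indeed, its imaginary part there is $\pi/2-\alpha\delta=0$, and its real part vanishes by the choice of $\varepsilon$. Its derivative at that point is $B/N$, where
$$B=\frac{i\alpha(\alpha-1)}k+\frac{\alpha^2}{1-ik},\qquad\operatorname{Re}B>0,$$
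and its second derivative is $O(N^{-2})$ on the disc. Using rising factorials, we also have
$$N^j\frac{D_j(s)}{D_0(s)}=\frac{N^j(N-\alpha s)_j}{(N)_j(\alpha s)_j}=\Big(\frac{1-ik}{ik}\Big)^j+o(1),\qquad\frac{1-ik}{ik}=-\frac{e^{i\delta}}{\cos\delta}.$$
Hence, uniformly for complex $v$ with $|v|\le3N^{1/10}$,
$$Q_j(v):=N^j\frac{D_j(s_*+i\sqrt Nv)}{D_0(s_*)}=\Big[\Big(-\frac{e^{i\delta}}{\cos\delta}\Big)^j+o(1)\Big]e^{-Bv^2/2}.$$
By Cauchy's estimates, the functions $\chi(N^{-1/10}v)Q_j(v)$ form a bounded family in the Schwartz class. Define
$$\Lambda_*\omega=-2ie^{i\pi(\theta-\beta)}\varepsilon^\beta\sqrt{2\pi N/B}\;D_0(s_*),$$
$$\psi_j(\xi)=\omega\,h_j(\beta)\,\chi(4\xi)\,e^{2\sigma\xi}\sqrt{\frac B{2\pi}}\int e^{i\sqrt Nv\xi}\,\chi(N^{-1/10}v)\,Q_j(v)\,dv.$$
These functions satisfy (ii). By (4.4) with $j=0$, the ratio $\Lambda_*/\Lambda$ lies between two fixed powers of $N$.

Without the factor $\chi(4\xi)$, the main term of (4.1) would be exactly $P_j$ times (4.5). Inserting that factor costs $O(\Lambda N^{-\infty})$, because the $v$ integral decreases rapidly in $\sqrt N\xi$ and $e^{2\sigma\xi}\le N^C$ on the support of $\phi$. This proves (4.1). ∎

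## 5. Construction of the profile

### 5.1. The effect of a tangency

On the annulus $|\xi|\le1$ consider
$$V(\xi,\eta)=\sum_{j=0}^Lc_jP_j(\eta)E_j(\xi),\qquad c_j\in\mathbb R.$$
Fix $K_*>1$, and take as free parameters
$$|\xi_0|\le\frac{2\pi}{\tau_*},\qquad|\eta_0|\le\frac12,\qquad\frac1{K_*}\le c_2\le K_*,\qquad|c_j|\le N^{9/4-j}\quad(3\le j\le L). \tag{5.1}$$
Determine $c_1$, and then $c_0$, by the tangency conditions
$$\partial_\eta V(\xi_0,\eta_0)=0,\qquad V(\xi_0,\eta_0)=0.$$
Both depend continuously on the parameters. All error terms in this subsection are uniform on (5.1).

Since $E_j\to1$ and $P_j\to H_j$,
$$c_1=-2c_2\eta_0+o(1),\qquad c_0=c_2(1+\eta_0^2)+o(1). \tag{5.2}$$
For $j\ge3$, the bound $|\eta|\le C\sqrt N$ gives $|c_jP_j|\le CN^{-1/4}(1+\eta^2)$. So on the whole annulus
$$V=c_2(\eta-\eta_0)^2+o(1)(1+\eta^2),\qquad|\partial_\xi^mV|\le C(m)(1+\eta^2). \tag{5.3}$$
For bounded $\eta$, the difference $V-c_2(\eta-\eta_0)^2$ tends to zero with all its derivatives.

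**Lemma 5.** *Put $M_*=N^2\varepsilon^{-p-1/2}\tau_*^{p+3/2}$. There are a number $\varphi_n\in[-\pi,\pi]$, independent of the parameters (5.1), and continuous functions $d_j>0$ on $[-\frac12,\frac12]$, independent of $n$, $L$ and $K_*$, such that*
$$-M_*I_j\big(f(e^{-\beta\xi}V)\big)=N^{2-j}\Big[(-1)^jd_j(\eta_0)H_j(\eta_0)\,c_2^p\,e^{i(\varphi+j\delta)}+o(1)\Big], \tag{5.4}$$
*where $\varphi=\tau_*\xi_0+\varphi_n$.*

*Proof.* By homogeneity of $f$, we must evaluate
$$\iint e^{i\tau_*\xi}\psi_j(\xi)\,e^{-p\beta\xi}f(V)\,\frac{P_jw}{\int P_j^2w}\,d\eta\,d\xi. \tag{5.5}$$

**Step 1: localization.** Where $|\eta-\eta_0|\ge1$, (5.3) gives $V\ge c(1+\eta^2)$. Hence $|\partial_\xi^mf(V)|\le C(m)(1+\eta^2)^p$ there. Each integration by parts in $\xi$ gains a factor $N^{-1/2}$. We may therefore insert $\chi(\eta-\eta_0)$ in (5.5), with error $O(N^{-\infty})$.

**Step 2: normal form.** On $|\eta-\eta_0|\le3$, the function $V(\xi,\cdot)$ has a unique critical point $\eta(\xi)=\eta_0+o(1)$, and $\eta(\xi_0)=\eta_0$. Put
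$$\varepsilon\mu(\xi)=V(\xi,\eta(\xi)),\qquad\zeta=\operatorname{sgn}(\eta-\eta(\xi))\sqrt{V-\varepsilon\mu(\xi)}.$$
Then $V=\varepsilon\mu(\xi)+\zeta^2$ and $\mu(\xi_0)=0$. By Taylor's formula, $\zeta$ is a smooth coordinate, and $\zeta-\sqrt{c_2}\,(\eta-\eta_0)\to0$ with all derivatives.

We have $\varepsilon^{-1}E_j'=-e_je^{-\xi}+o(1)$. Together with (5.2), this gives, with all derivatives,
$$\mu'(\xi)=\varepsilon^{-1}(\partial_\xi V)(\xi,\eta(\xi))=c_2\,\ell(\eta_0)\,e^{-\xi}+o(1),$$
where
$$\ell(\eta_0)=(1-\eta_0^2)(e_2-e_0)+2\eta_0^2(e_1-e_0)>0.$$
Thus $1/C\le\mu'\le C$ on $[-1,1]$, and each derivative of $\mu$ is bounded. The localized integral equals
$$\iint e^{i\tau_*\xi}\psi_j(\xi)\,f\big(\varepsilon\mu(\xi)+\zeta^2\big)\,a(\xi,\zeta)\,d\zeta\,d\xi. \tag{5.6}$$
The amplitude $a$ is bounded in $C^\infty$, has uniformly bounded support in $\zeta$, and satisfies
$$a(\xi_0,0)=\frac{H_j(\eta_0)\,e^{-\eta_0^2/2}}{j!\sqrt{2\pi c_2}}+o(1).$$

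**Step 3: the singularity of $f$.** The distribution $\hat f$ is homogeneous, so $\hat f(-\lambda)=c_f\lambda^{-p-1}$ for $\lambda>0$. We have $c_f\ne0$. Otherwise, since $f$ is real, $\hat f$ would be supported at $0$, and $f$ would be a polynomial.

In (5.6), replace $f$ by its product $f_c$ with a fixed smooth cutoff equal to $1$ on a sufficiently large interval. The function $f-f_c$ is a smooth symbol. Its Fourier transform therefore decreases rapidly at infinity, together with all derivatives. Put
$$b(\xi,\lambda)=\hat f_c(-\lambda)\int e^{-i\lambda\zeta^2}a(\xi,\zeta)\,d\zeta.$$
This function and its $\xi$ derivatives are bounded. By stationary phase in $\zeta$, as $\lambda\to+\infty$,
$$b(\xi,\lambda)=c_f'\,\lambda^{-p-3/2}\big(a(\xi,0)+O(\lambda^{-1})\big),\qquad c_f'=\sqrt\pi\,e^{-i\pi/4}c_f. \tag{5.7}$$
The error bound persists under $\partial_\xi$ and $\lambda\partial_\lambda$. Fourier inversion and the substitution $\lambda=\tau_*v/\varepsilon$ turn (5.6) into
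$$\frac{\tau_*}{2\pi\varepsilon}\iint e^{i\tau_*(\xi-v\mu(\xi))}\psi_j(\xi)\,b(\xi,\tau_*v/\varepsilon)\,d\xi\,dv. \tag{5.8}$$

**Step 4: evaluation.** Choose a fixed $\chi_1\in C_c^\infty(0,\infty)$ that equals $1$ near a compact interval containing all values of $1/\mu'$. On the support of $1-\chi_1$ we have $|1-v\mu'|\ge c(1+|v|)$. Integration by parts in $\xi$ shows that this part of (5.8) is $O(N^{-\infty})$.

By (5.7), the function
$$b_1(\xi,v)=(\tau_*/\varepsilon)^{p+3/2}\chi_1(v)\,b(\xi,\tau_*v/\varepsilon)$$
is bounded in $C^\infty$. Let $\hat b_1$ be its Fourier transform in $v$. With $\xi=\xi_0+t/\tau_*$, the remaining part of (5.8) equals
$$\frac{\varepsilon^{p+1/2}}{\tau_*^{p+3/2}}\cdot\frac{e^{i\tau_*\xi_0}}{2\pi}\int e^{it}\,\psi_j(\xi)\,\hat b_1\big(\xi,\tau_*\mu(\xi)\big)\,dt.$$
Since $|\tau_*\mu(\xi)|\ge c|t|$, the integrand is $O(\langle t\rangle^{-2})$. For bounded $t$ we have $\xi=O(1/N)$, so
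$$\psi_j(\xi)=\psi_j(0)+O(N^{-1/2}),\qquad\tau_*\mu(\xi)=\mu'(\xi_0)\,t+O(1/N).$$
By Fourier inversion, the $t$ integral divided by $2\pi$ is
$$\frac{\psi_j(0)}{\mu'(\xi_0)}\,b_1\Big(\xi_0,\frac1{\mu'(\xi_0)}\Big)+o(1)=c_f'\,\psi_j(0)\,a(\xi_0,0)\,\mu'(\xi_0)^{p+1/2}+o(1).$$
Substituting the values of $\psi_j(0)$, $a(\xi_0,0)$ and $\mu'(\xi_0)$ proves (5.4), with $\varphi_n=\arg(-c_f'\omega)$ and
$$d_j(\eta_0)=\frac{|c_f'|\,\Gamma(j+\alpha\beta)}{j!\sqrt{2\pi}\,\cos^j\delta}\;\ell(\eta_0)^{p+1/2}e^{-\eta_0^2/2}.\qquad∎$$

### 5.2. Proof of Theorem 1(a)

It suffices to find a nonzero $W\in X$ with
$$W=-M_*\Lambda_*^{-1}Rf(W), \tag{5.9}$$
because then $U=(M_*/\Lambda_*)^{1/(p-1)}W$ solves (2.2).

Add to (5.1) real parameters $c_j'$ with $|c_j'|\le N^{9/4-j}$ for $0\le j\le L$. Set
$$z_j=c_j+ic_j',\qquad W_0=\sum_{j=0}^LP_j\operatorname{Re}(z_j\Phi_j),\qquad W=W_0+r.$$
By Proposition 4(i), equation (5.9) holds if
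$$r=-M_*\mathcal Ef(W_0+r),\qquad z_j=Z_j:=-M_*I_j\big(f(W_0+r)\big)\quad(0\le j\le L). \tag{5.10}$$

**The equation for $r$.** By Proposition 4(iii),
$$\|W_0\|\le CN^{9/4}\varepsilon^{-\beta},\qquad|W_0-e^{-\beta\xi}V|\le CN^{9/4}\varepsilon^L\quad\text{on }|\xi|\le1.$$
Both $M_*$ and $N^{9/4}\varepsilon^{-\beta}$ are constant multiples of powers of $N$ that do not depend on $L$. So on the unit ball of $X$, the map $r\mapsto-M_*\mathcal Ef(W_0+r)$ has size and Lipschitz constant at most $CN^{C_2-L/2}$.

For $L>2C_2$ and large $N$, this map has a unique fixed point in that ball. The fixed point depends continuously on the parameters and satisfies $\|r\|\le CN^{C_2-L/2}$. Since $I_j$ involves only the annulus $|\xi|\le1$,
$$\big|Z_j+M_*I_j\big(f(e^{-\beta\xi}V)\big)\big|\le CN^{C_3-j}\big(N^{-L/2}+\varepsilon^L\big).$$
Recall that $\varepsilon$ is a constant multiple of $N^{1-\alpha}$ and that $\alpha>1$. We now fix $L$ so large that the right side is $o(N^{2-j})$ and $W-e^{-\beta\xi}V=o(1)$ on the annulus. Then $Z_j$ is given by the right side of (5.4).

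**The equations for $z_j$.** We use the Poincaré–Miranda theorem: a continuous map from a box in $\mathbb R^m$ to $\mathbb R^m$ has a zero if, for each $i$, its $i$-th component has opposite signs on the two $i$-th faces.

Let $\delta_1=\frac12\min(\delta,\pi-2\delta)$. Use $\varphi=\tau_*\xi_0+\varphi_n$ as a coordinate in place of $\xi_0$, and restrict it to $|\varphi-\pi/2|\le\delta_1$. This is compatible with (5.1). On this interval, both $\cos(\varphi+\delta)$ and $\cos(\varphi+2\delta)$ are strictly negative. Pair the $2L+2$ real equations with the $2L+2$ coordinates as follows.

1. Pair $\operatorname{Re}Z_0-c_0$ with $\varphi$. By (5.2) and (5.4),
$$\operatorname{Re}Z_0-c_0=N^2\big(d_0(\eta_0)\,c_2^p\cos\varphi+o(1)\big).$$
This has opposite signs at $\varphi=\pi/2\pm\delta_1$.

2. Pair $\operatorname{Re}Z_1-c_1$ with $\eta_0$. We have
$$\operatorname{Re}Z_1-c_1=N\big(d_1(\eta_0)\,c_2^p\,|\cos(\varphi+\delta)|\,\eta_0+o(1)\big).$$
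This has opposite signs at $\eta_0=\pm\frac12$.

3. Pair $\operatorname{Re}Z_2-c_2$ with $c_2$. We have
$$\operatorname{Re}Z_2-c_2=d_2(\eta_0)(1-\eta_0^2)\,|\cos(\varphi+2\delta)|\,c_2^p-c_2+o(1).$$
The coefficient of $c_2^p$ lies between two positive constants that do not depend on $K_*$ or $n$. Since $p>1$, we can fix $K_*$ so that, for large $N$, this expression is negative at $c_2=1/K_*$ and positive at $c_2=K_*$.

4. Pair $\operatorname{Re}Z_j-c_j$ with $c_j$ for $j\ge3$, and $\operatorname{Im}Z_j-c_j'$ with $c_j'$ for all $j$. The sign conditions hold because $|Z_j|\le CN^{2-j}<N^{9/4-j}$.

Hence (5.10) has a solution for all large $n$. On the annulus, $W=e^{-\beta\xi}V+o(1)$. Since $c_2\ge1/K_*$, (5.3) shows that $W\not\equiv0$. Finally, $U=-Rf(U)$ belongs to $C_0$. ∎

## 6. Smooth compactly supported data

### Proof of Theorem 1(b)

The dimension is now fixed, and constants may depend on it. In this section $C_0$ denotes the function space $C_0(\mathbb R^n)$.

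**Rescaled time steps.** Put $T_m=2^{-m}T$ and $F_m(v)=T_m^{p\beta}F(T_m^{-\beta}v)$. The hypothesis on $F$ gives
$$\|F_m-f\|_{C^1(I)}\le C(I)\,T_m^{(p-q)\beta}$$
on every bounded interval $I$.

For $v_0\in C_0$ near $U$, let $v$ solve (1.2) on $[0,\frac12]$ with nonlinearity $F_m$ and datum $v_0$. Define
$$\mathcal F_m(v_0)(y)=2^{-\beta}v\big(2^{-1/2\alpha}y,\tfrac12\big).$$
Define $\mathcal F$ in the same way with nonlinearity $f$. Part (a) gives $\mathcal F(U)=U$.

Duhamel's formula and Gronwall's inequality with the integrable kernel $t^{-\theta}$ show that, for small $T$, these maps are defined and $C^1$ on a common ball about $U$. On that ball,
$$\|\mathcal F_m-\mathcal F\|\le CT_m^{(p-q)\beta},\qquad\sup_m\|D\mathcal F_m-D\mathcal F\|\to0\quad\text{uniformly as }T\to0. \tag{6.1}$$

**The linearization.** Let $\mathcal B=D\mathcal F(U)$ and $\mathcal B_0g=2^{-\beta}(S(\frac12)g)(2^{-1/2\alpha}\,\cdot)$. Then
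$$\mathcal B_0^mg=2^{-m\beta}\big(S(1-2^{-m})g\big)(2^{-m/2\alpha}\,\cdot),$$
so $\mathcal B_0$ has spectral radius at most $2^{-\beta}$.

The difference $\mathcal B-\mathcal B_0$ is a rescaled Duhamel integral whose kernel is integrable in space and time. It involves the potential $f'(v(t))$, where $v$ is the self-similar solution. This potential vanishes at spatial infinity, uniformly for $0\le t\le\frac12$. So $\mathcal B-\mathcal B_0$ maps the unit ball to an equicontinuous family that vanishes uniformly at infinity, and it is compact.

The spectrum of $\mathcal B$ in $\{|z|>2^{-\beta}\}$ therefore consists of isolated eigenvalues of finite multiplicity. Choose
$$\max\big(2^{-\beta},2^{-(p-q)\beta}\big)<\varrho<1$$
so that the circle $|z|=\varrho$ contains no spectrum. Let $C_0=X_s\oplus X_u$ be the spectral splitting for the inside and outside of this circle, with projections $\pi_s,\pi_u$. The space $X_u$ is finite-dimensional. By density there is a finite-dimensional subspace $Y\subset C_c^\infty$ with $C_0=X_s\oplus Y$.

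**The fixed point.** Choose a small $g_*\in C_0$ with $U+g_*\in C_c^\infty$. Let $\mathcal X$ be the space of sequences $(g_m)_{m\ge0}$ in $C_0$ with finite norm $\sup_m\varrho^{-m}\|g_m\|$. Given $h\in\mathcal X$, set
$$g_m=\mathcal B^mg_s+\sum_{0\le l<m}\mathcal B^{m-1-l}\pi_sh_l-\sum_{l\ge m}\mathcal B^{m-1-l}\pi_uh_l.$$
Here $g_s\in X_s$ is uniquely determined by the requirement $g_0\in g_*+Y$. The sequence satisfies $g_{m+1}=\mathcal Bg_m+h_m$. It depends linearly on $(g_*,h)$, and
$$\|g\|_{\mathcal X}\le C\big(\|g_*\|+\|h\|_{\mathcal X}\big).$$

Now substitute
$$h_m=\mathcal F_m(U+g_m)-U-\mathcal Bg_m.$$
By (6.1) and the choice of $\varrho$, the map $g\mapsto h$ sends $0$ to a sequence of norm $O(T^{(p-q)\beta})$. Its Lipschitz constant is arbitrarily small on a sufficiently small ball of $\mathcal X$, once $T$ is small. Choose first the radius of this ball, then $g_*$, and then $T$. The contraction principle yields a sequence with
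$$U+g_{m+1}=\mathcal F_m(U+g_m),\qquad\|g_m\|\le C\varrho^m,\qquad U+g_0\in C_c^\infty.$$

Take $u_0(x)=T^{-\beta}(U+g_0)(T^{-1/2\alpha}x)$. By scaling and induction, the solution of (1.2) exists up to each time $T-T_m$, and
$$T_m^\beta\,u\big(T_m^{1/2\alpha}y,\,T-T_m\big)=U(y)+g_m(y).$$
Continuous dependence on the datum and the nonlinearity over the rescaled interval $[0,\frac12]$ gives (1.3) at the intermediate times as well. ∎

### Proof of Corollary 2

If $\alpha>1$, apply Theorem 1 with $\theta=0$ and $F=f=|u|^{p-1}u$. This function is a polynomial only when $p$ is an odd integer.

If $\alpha\le1$, then $S(t)$ is convolution with a probability measure. Put $m=\|u_0\|$ and $\lambda=pm^{p-1}$, and write (1.1) as
$$u_t+(A+\lambda)u=\lambda u-|u|^{p-1}u.$$
For $|u|\le m$ the right side has modulus at most $\lambda m$. The corresponding Duhamel map therefore preserves the ball $\|u\|\le m$. The solution stays in this ball and is global. ∎

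## References

1. M. Cadiot, A. D. Ionescu, S. Palasek, *Finite-time blow-up for the real-valued defocusing energy-supercritical NLW*, arXiv:2610.06678.
2. M. Chaves, V. A. Galaktionov, *$L^\infty$ and decay estimates in higher-order semilinear diffusion–absorption equations*, J. Math. Anal. Appl. 341 (2008).
3. J. W. Cholewa, A. Rodríguez-Bernal, *Critical and supercritical higher order parabolic problems in $\mathbb R^N$*, Nonlinear Anal. 104 (2014).
4. C. Collot, P. Raphaël, J. Szeftel, *On the stability of type I blow up for the energy super critical heat equation*, arXiv:1605.07337.
5. V. A. Galaktionov, *Five types of blow-up in a semilinear fourth-order reaction-diffusion equation: an analytic-numerical approach*, arXiv:0901.4307.
6. H.-C. Grunau, W. von Wahl, *Regularity of weak solutions of semilinear parabolic systems of arbitrary order*, J. Anal. Math. 62 (1994).
7. F. Merle, P. Raphaël, I. Rodnianski, J. Szeftel, *On blow up for the energy super critical defocusing nonlinear Schrödinger equations*, Invent. Math. 227 (2022).
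8. C. Miao, B. Yuan, B. Zhang, *Well-posedness of the Cauchy problem for the fractional power dissipative equations*, Nonlinear Anal. 68 (2008).
9. F. Shao, D. Wei, Z. Zhang, *On blow-up for the supercritical defocusing nonlinear scalar wave equation*, arXiv:2610.19757.
10. E. M. Stein, G. Weiss, *Introduction to Fourier Analysis on Euclidean Spaces*, Princeton University Press, 1971.
11. T. Tao, *Finite-time blowup for a supercritical defocusing nonlinear wave system*, Anal. PDE 9 (2016).
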